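\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[capitalize]{cleveref}
\numberwithin{equation}{section}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\def\IR{\mathbb R}
\def\IC{\mathbb C}
\def\IZ{\mathbb Z}
\def\eps{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Degeneration of conformal metrics with maximal first eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed manifold of dimension $n\geq 3$ carries a smooth conformal class in
which the first eigenvalue has a unique maximizer, and the conformal factor of this
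maximizer vanishes outside a prescribed ball. In particular, unique continuation
fails for $n$-harmonic maps into spheres, already in dimension three. It also fails
for $p$-harmonic maps from smooth three-manifolds to $\IR^4$, for every $p>2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq3$. For a
non-negative function $0\neq f\in L^{n/2}(M)$ we write $dV_f=f^{n/2}dV_g$ and
\[
\lambda_1(f)=\inf_u\frac{\int_M f^{(n-2)/2}|du|^2\,dV_g}{\int_M u^2\,dV_f},
\qquad \bar\lambda_1(f)=\lambda_1(f)\,V_f(M)^{2/n},
\]
where $u$ ranges over smooth functions with $\int u\,dV_f=0$. If $f$ is smooth and
positive, $\lambda_1(f)$ is the first eigenvalue of the metric $fg$. The supremum
$\Lambda_1(M,[g])$ of $\bar\lambda_1$ over such $f$ is finite \cite{LY,EI}. The
basic question is whether a Riemannian metric attains it.

On surfaces this is so up to finitely many conical points \cite{Pet14}. For
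$n\geq3$, Matthiesen \cite{Mat} obtained strictly positive maximizers under an
additional $L^p$-bound on the scalar curvature, $p>n/2$. Without a curvature
constraint, Petrides \cite{Pet22} and Vinokurov \cite{Vin} found a H\"older
continuous maximizer $f=|d\Phi|^2$. Here $\Phi$ is an $n$-harmonic map to a sphere
(see also \cite{KM}), that is,
\begin{equation}\label{nharm}
\dv(|d\Phi|^{n-2}\nabla\Phi)+|d\Phi|^n\Phi=0 .
\end{equation}
The tensor $fg$ is a smooth metric away from $\{d\Phi=0\}$, so what remains of the
question is the size of this set.

This is a problem of unique continuation. As pointed out in \cite{Vin}, even for
scalar $p$-harmonic functions in dimension $n\geq3$ a critical set of positive
measure has not been excluded. Unique continuation is known for $p=2$ \cite{Aro},
and for scalar equations in the plane or with a two-dimensional symmetry reduction
\cite{Man,Mer}; see \cite{GM} for the general problem. The counterexamples in
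\cite{Pli,Mil,Mar} have non-smooth coefficients.

We prove that the maximizer can degenerate on nearly all of $M$, in every dimension
$n\ge3$ and for smooth conformal classes.

\begin{thm}\label{main}
Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq3$ and
let $\Omega\subset M$ be open and non-empty. There are a smooth metric $g$, equal to
$g_0$ outside $\Omega$, and a smooth $n$-harmonic map
$\Phi\colon(M,g)\to S^{2n-2}$ such that
\begin{itemize}
\item[(i)] $\{d\Phi\neq0\}$ is diffeomorphic to $(0,1)\times T^{n-1}$ and
relatively compact in $\Omega$,
\item[(ii)] $\bar\lambda_1(|d\Phi|^2)=\Lambda_1(M,[g])$,
\item[(iii)] $\bar\lambda_1(f)<\Lambda_1(M,[g])$ for every non-negative
$0\ne f\in L^{n/2}$ which is not a constant multiple of $|d\Phi|^2$.
\end{itemize}
Moreover, $\Lambda_1(M,[g])$ can be made arbitrarily large.
\end{thm}

\begin{rem}
By the result on surfaces quoted above, the assumption $n\geq3$ is sharp. Our maps
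are vector valued and our metrics are not analytic. We do not decide unique
continuation for the Euclidean $p$-Laplace equation.
\end{rem}

The theorem shows that the curvature bound in \cite{Mat} is essential, see
\cref{conf_spec}. Its proof also gives counterexamples to unique continuation for
the $p$-Laplace system for all $p>2$, see \cref{ucp}.

The plan is to let the frequency of a decaying solution on $\IR\times T^{n-1}$ tend
to infinity within finite distance, as in the linear examples of Pli\'s and Miller
\cite{Pli,Mil}; see also \cite{KLP}. From them we take the idea of planting and
removing negligible waves. There the coefficients raise the frequency, and this
prevents them from being smooth. Here the nonlinearity raises it. A plane wave can
become unstable to a periodic modulation. While the modulation is present, the wave
can be displaced by one of slightly higher frequency. Removing the modulation
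directly costs more than was gained. However, a modulation of shorter wavelength can
destroy the first one, and it is much cheaper to remove. This gives a cycle with a
net gain. Chaining resonant interactions in this way is in the spirit of
\cite{CKSTT}. We correct the resulting approximate solution by the adjoint method
familiar from \cite{Cor}.

\Cref{proof_main} contains the proof of \cref{main}, and \cref{appl} the two
applications.

\section{Proof of the theorem}\label{proof_main}

We write $m=n-1$, $T^m=\IR^m/2\pi\IZ^m$ and $\Delta=\dv\nabla$. The theorem concerns
$p=n$, but in \cref{waves}, \cref{cascade} and \cref{model_lem} any $p>2$ is
allowed. We put
\[
s=\frac{p-2}2,\qquad \beta=(p-1)^{-1/2},\qquad K=1+\beta^2=p\beta^2 .
\]
A quantity is $O(h^\infty)$ if it and all its derivatives are $O(h^N)$ for every $N$.

\subsection{Modulated plane waves}\label{waves}

Consider the system $\dv(a\nabla U^j)=0$, $a=|dU|^{p-2}$, for $\IC^m$-valued
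functions of $(t,x)\in\IR\times\IR^m$. For $w=\log U^j$ it reads
\begin{equation}\label{logeq}
\Delta w+\nabla w\cdot\nabla w+\nabla\log a\cdot\nabla w=0 ,
\end{equation}
with the complex bilinear product. The plane wave $e^{-\beta t+i\kappa\cdot x}$,
$|\kappa|=1$, is a solution. We linearize at it and abbreviate
\[
\sigma=\kappa\cdot\xi,\qquad z=\lambda(p\beta-\lambda),\qquad
\varrho=\frac{4\sigma^2}{|\xi|^4},\qquad
H(\kappa,\xi)=\frac{|\xi|^2}2\,\frac{\varrho}{1-\varrho}.
\]
A perturbation $e^{\lambda t+i\xi\cdot x}$ of $\log a$ perturbs $w$ by
\begin{equation}\label{response}
-\frac{\beta\lambda+\sigma}{z+|\xi|^2+2\sigma}\,e^{\lambda t+i\xi\cdot x}.
\end{equation}
Together with the perturbation of $\bar w$, this changes $\log|dU|^{p-2}$ by
$\chi e^{\lambda t+i\xi\cdot x}$, where
\begin{equation}\label{chi}
\chi=-\frac sK\sum_\pm\frac{\beta^2z\pm K\sigma+\sigma^2}{z+|\xi|^2\pm2\sigma},
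\qquad
\chi|_{z=0}=s\Big(1-\frac{|\xi|^2}{2K}\Big)\frac{\varrho}{1-\varrho}.
\end{equation}
We call $\xi$ \emph{resonant} for $\kappa$ if $\chi|_{z=0}=1$. The equation $\chi=1$
is quadratic in $z+|\xi|^2$, with roots of opposite signs. Hence
$\partial_\lambda\chi\neq0$ at $\lambda=0$ for resonant $\xi$.

A \emph{configuration} consists of finitely many unit vectors $\kappa_j^\circ$, one
or two of which are called \emph{active}, and of one or two linearly independent
\emph{patterns} $\xi_i^\circ$. With $\mathcal Z$ the lattice generated by the
patterns, we require:
\begin{itemize}
\item[(a)] $|\xi|^2\neq2|\kappa_j^\circ\cdot\xi|$ for all $j$ and all
$0\neq\xi\in\mathcal Z$.
\item[(b)] The elements of $\mathcal Z$ that are resonant for an active vector are
exactly the $\pm\xi_i^\circ$.
\item[(c)] Two active vectors occur only with a single pattern $\xi^\circ$, and they
are mirror images in the hyperplane $(\xi^\circ)^\perp$.
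\end{itemize}
For $\kappa_j,\xi_i$ near these vectors we look for \emph{waves} $e^{w_j}$ with
\[
w_j=i\kappa_j\cdot x+R_j(t)+\phi_j,\qquad
a=\Big(\sum_{j\text{ active}}|de^{w_j}|^2\Big)^s .
\]
Here $R_j$ is real, and $\phi_j$ is a periodic function of the angles $\xi_i\cdot x$
with mean zero and real Fourier coefficients. Let $y_i$ denote the Fourier
coefficient of $\log a$ at $\xi_i$. For active $j$ let $c_j$ be proportional to
$e^{2R_j}$, with $\sum c_j=1$.

\begin{lem}\label{formal}
One can express $\phi_j$, $\dot R_j$ and $\dot y_i$ as smooth functions of
$(y,c,\kappa,\xi)$ so that, along solutions of the resulting ordinary differential
equation, all $w_j$ satisfy \eqref{logeq} up to an error which vanishes to infinite
order at $(y,\kappa,\xi)=(0,\kappa^\circ,\xi^\circ)$, uniformly in $c$. The Taylor
series of these functions are unique.
\end{lem}

\begin{proof}
We expand in $(y,\kappa-\kappa^\circ,\xi-\xi^\circ)$, with coefficients that are
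smooth in $c$ and trigonometric polynomials in the angles. In degree one,
$\dot y=0$ and $\phi_j$ is given by \eqref{response} with $\lambda=0$. Since
$\dot y$ has degree at least two and $\dot c$ degree at least one, differentiation
in $t$ raises the degree. In each higher degree we therefore obtain a real linear
system for every Fourier mode, whose right-hand side is already known.

By (a) we can eliminate the $\phi_j$. By (c) all active vectors have the same
$\chi$, so the remaining equation has a coefficient independent of $c$. At a
non-resonant $\xi\neq0$ this coefficient is $1-\chi\neq0$, and we solve for the
Fourier coefficient of $\log a$. At $\xi_i$ that coefficient is prescribed, and we
solve for $\dot y_i$, which enters with the factor $\partial_\lambda\chi\ne0$. At
$\xi=0$ the unknowns $\dot R_j$ enter through the invertible expression
$p\beta\dot R_j+2s\beta\sum_l c_l\dot R_l$. Borel's lemma finishes the proof.
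\end{proof}

We need the leading terms. Suppose that $y_i^2$, $\kappa-\kappa^\circ$ and
$\xi-\xi^\circ$ are $O(h)$, and that the lengths of the active $\kappa_j$ differ by
$O(h^2)$. Translating an angle by $\pi$ shows that $\dot y_i$ is odd in $y_i$ and
even in the other variable; we keep this symmetry in the Borel sum. Thus
\begin{equation}\label{amp}
\frac{d}{dt}y_i^2=y_i^2\Big(\sum_jc_jd_i(\kappa_j)-\sum_lB_{il}y_l^2+O(h^2)\Big),
\end{equation}
where $d_i(\kappa)/2$ is the linear growth rate of the pattern $\xi_i$ over the
single plane wave with frequency $\kappa$. The constants $B_{il}$ do not depend on
$c$, because mirror image waves have complex conjugate $\phi_j$ and contribute
equally to $a$.

Next we average \eqref{logeq} over the angles. Write $H_i(\kappa)=H(\kappa,\xi_i)$.
By \eqref{response}, the mean of $\nabla\phi_j\cdot\nabla(\phi_j+\log a)$ is
$\sum_iy_i^2H_i(\kappa_j)$ to leading order. So any two waves satisfy, up to
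$O(h^\infty)$,
\begin{equation}\label{rate}
\begin{split}
p\beta(\dot R_j-\dot R_l)={}&(|\kappa_l|^2-|\kappa_j|^2)(1+O(h))\\
&+\sum_iy_i^2\big(H_i(\kappa_j)-H_i(\kappa_l)+O(h)\big).
\end{split}
\end{equation}
If there is only one pattern, then for given $a$ the series $\dot R_j$ depends on
$\kappa_j$ only through $|\kappa_j|^2$ and $\sigma^2$. For two active waves these
quantities differ by $O(h)$, so the last $O(h)$ in \eqref{rate} improves to
$O(h^2)$. Put
\[
J_i=B_{ii}y_i^2,\qquad b_1=\frac{B_{12}}{B_{22}},\qquad b_2=\frac{B_{21}}{B_{11}},
\qquad \gamma_i=\frac{\partial_\varrho H_i}{B_{ii}\,\partial_\varrho d_i},
\]
where the derivatives are taken at resonance with $|\kappa|$ and $|\xi_i|$ fixed.
Then two active waves satisfy
\begin{equation}\label{exchange}
p\beta(\dot R_j-\dot R_l)=|\kappa_l|^2-|\kappa_j|^2
+\gamma_iJ_i\big(d_i(\kappa_j)-d_i(\kappa_l)\big)+O(h^3).
\end{equation}

The following lemma is the source of the gain in frequency. The decisive point is
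that $b_1$ and $b_2$ stay bounded while $\gamma_1/\gamma_2$ is large.

\begin{lem}\label{choice}
There are independent vectors $\xi^1,\xi^2$ and distinct unit vectors
$\kappa^{-1},\kappa^0,\kappa^1,\kappa^2$ in $\IR^2$ with the following properties.
\begin{itemize}
\item[(i)] $\kappa^0$ and $\kappa^2$ are the mirror images of $\kappa^1$ in
$(\xi^1)^\perp$ and $(\xi^2)^\perp$. One rotation takes $(\kappa^{-1},\kappa^0)$ to
$(\kappa^1,\kappa^2)$. The vectors lie in a small arc, in the order
$\kappa^{-1},\kappa^1,\kappa^0,\kappa^2$.
\item[(ii)] With $\kappa^1$ active, all these vectors form a configuration.
\item[(iii)] $B_{ii}>0$, $\partial_\varrho d_i>0$, $1<b_i<3/2$ and
$\gamma_1>200\gamma_2>0$.
\item[(iv)] $H_1(\kappa^{-1})<0<H_1(\kappa^1)$ and $0<H_2(\kappa^0)<H_2(\kappa^1)$.
\item[(v)] The unit vectors perpendicular to $\kappa^0$ satisfy (a) for $\IZ\xi^1$,
and $H_1<0$ for them.
\end{itemize}
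\end{lem}

\begin{proof}
Let $q_1=1$, and let $q_2=q>20+p$ be transcendental over
$\mathbb Q(\sqrt{2/p})$. For small $\eps$ put $\kappa^1=(0,1)$ and
$\xi^i=(\eps q_i,-\eps^2Q_i/\sqrt{2p})$. By \eqref{chi}, resonance determines
$Q_i=q_i^2+O(\eps^2)$ as an analytic function of $\eps$. The other vectors are
defined by (i). The first coordinates of $\kappa^{-1},\kappa^0,\kappa^1,\kappa^2$
are $2\eps P/\sqrt{2p}+O(\eps^2)$ with $P=1-q,\,1,\,0,\,q$, which gives their order.

For $\xi=l_1\xi^1+l_2\xi^2$ we have, as $\eps\to0$,
\[
\eps^{-2}|\xi|^2\to(l_1+l_2q)^2,\qquad
\eps^{-2}\sqrt{2p}\,\sigma\to2P(l_1+l_2q)-(l_1+l_2q^2).
\]
Suppose the limit of $\eps^{-2}(|\xi|^2+2\sigma)$ vanishes. We compare coefficients
in $q$ and use $0<\sqrt{2/p}<1$. The constant term gives $l_1=0$, and the remaining
terms give $l_2=0$. For $\kappa^1$ the resonance condition tends to
$(l_1+l_2q)^4=(l_1+l_2q^2)^2$, whose only non-zero solutions are $(\pm1,0)$ and
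$(0,\pm1)$. In (v) we have $|\sigma|\sim|l_1|\eps$. So the countably many analytic
functions which (ii) and (v) require to be non-zero do not vanish identically, and
we take $\eps$ outside their zero sets. For $\xi^i$ we have
$\varrho\to\frac2p(2P/q_i-1)^2$, while $\varrho\to\infty$ in (v). This gives (iv)
and (v).

To prove (iii), put $X=\eps x_1$, $Y=\eps^2x_2/\sqrt{2p}$, $T=\eps^2t$ and
\[
w=-\beta t+ix_2+\tfrac2p\re\omega+i\sqrt{2/p}\,\im\omega .
\]
Then $\log a=-2s\beta t+\frac{4s}p\re\omega+\text{const}+O(\eps^2)$. After division
by $\eps^2$, equation \eqref{logeq} is analytic in $\eps$, and at $\eps=0$ it
becomes
\[
\beta\big(\tfrac{3p}2-1\big)\omega_T+\beta s\,\bar\omega_T
=\omega_{XX}+i\omega_Y+\omega_X^2+\nu(\omega+\bar\omega)_X^2,
\qquad \nu=\frac{p-2}{4p}\in(0,\tfrac14).
\]
The finitely many linear systems which determine $\eps^{-2}d_i$ and
$\eps^{-2}B_{il}$ stay invertible at $\eps=0$, so we may compute in this limit.

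Let $E_i=e^{i(q_iX-Q_iY)}$ and $\Sigma=q_1^2+q_1q_2+q_2^2$. If $\omega$ begins with
$A_1E_1+A_2E_2$, where $A_i=py_i/2s$, then at $Q_i=q_i^2$ its non-constant quadratic
terms are
\begin{multline*}
-\sum_iA_i^2\Big(\frac{1+\nu}2E_i^2+\frac\nu6\bar E_i^2\Big)\\
-A_1A_2\Big((1+\nu)E_1E_2+\frac{\nu q_1q_2}{\Sigma}\bar E_1\bar E_2
+\nu\,\frac{q_1E_1\bar E_2-q_2\bar E_1E_2}{q_1-q_2}\Big).
\end{multline*}
We now take the coefficient of $E_1$ in the cubic terms. The term $\omega_X^2$
contributes $2\nu q_1q_2A_1A_2^2$. With $q_\pm=q_1\pm q_2$, the last term
contributes
\[
-2\nu\big(1+\tfrac43\nu\big)q_1^2A_1^3
-2\nu q_2\big(q_++\nu q_+^3/\Sigma-\nu q_-\big)A_1A_2^2 .
\]
Since $q_+^3-q_-\Sigma=q_2(3\Sigma-q_2^2)$, we obtain
\[
\beta\big(\tfrac{3p}2-1\big)\frac{\partial_T A_1}{A_1}
=Q_1-q_1^2-2\nu\Big[\big(1+\tfrac43\nu\big)q_1^2A_1^2
+\Big(1+3\nu-\frac{\nu q_2^2}\Sigma\Big)q_2^2A_2^2\Big]
\]
to this order, and symmetrically for $A_2$. The limits of $b_1,b_2$ therefore lie
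between $(1+2\nu)/(1+\frac43\nu)>1$ and $(1+3\nu)/(1+\frac43\nu)<\frac32$. In the
limit $Q_i=q_i^2\sqrt{p\varrho/2}$. So each of $B_{ii}$, $\partial_\varrho d_i$ and
$\partial_\varrho H_i$ is asymptotic to $\eps^2q_i^2$ times a positive constant
independent of $i$. Hence $\gamma_1/\gamma_2\to q^2>400$.
\end{proof}

\subsection{A frequency cascade}\label{cascade}

On the scale of its wavelength, our approximate solution will be close to one of the
following objects.

\begin{defn}\label{model}
A \emph{model} consists of weights $c_j\geq0$ with $\sum c_j=1$ and a map
$U=e^{-\beta\tau}F(x)\colon\IR\times\IR^m\to\IC^m$. Here
$F^j=A_je^{i\kappa_j\cdot x}$ with $|A_j|=1$, for a basis $\kappa_1,\dots,\kappa_m$
of unit vectors. For one index $j$ with $c_j=0$ we allow instead
\[
F^j=Ae^{i\kappa_j\cdot x}+A'e^{i\kappa'\cdot x},\qquad(A,A')\neq0 ,
\]
where $\kappa'\neq\kappa_j$ is a unit vector whose $j$-th coordinate in this basis
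is neither $0$ nor $-1$.
\end{defn}

\begin{prop}\label{cascade_prop}
For every large power $L$ of $2$ there are a metric $\bar g=d\tau^2+\Gamma(\tau)$ on
$[0,\infty)\times T^m$, a map $U$ to $\IC^m$, and positive functions $k(\tau)$,
$r_j(\tau)$ such that the following holds.
\begin{itemize}
\item[(i)] Near $\tau=0$ we have $\Gamma=dx^2$, $k=1$, $r_j=e^{-\beta\tau}$ and
$U^j=r_je^{ix_j}$.
\item[(ii)] $k^{-2}\Gamma$ stays in a compact set of flat metrics independent of
$L$, and equals $dx^2$ for large $\tau$. The function $k$ is bounded below
independently of $L$, tends to infinity, and $\int k^{-1}d\tau<\infty$.
\item[(iii)] All derivatives of positive order of $\log k$, $\log r_j+\beta\tau$ and
$k^{-2}\Gamma$ tend to zero as $L+\tau\to\infty$. Along any sequence of base points
with $L\to\infty$, a subsequence of $(U^j/r_j,\ r_j^2/\sum r_l^2)$, lifted to the
universal cover, converges smoothly to the data $(F^j,c_j)$ of a model.
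\item[(iv)] With $a=k^{p-n}|dU|_{\bar g}^{p-2}$, the errors
$(r_ja)^{-1}\dv_{\bar g}(a\nabla U^j)$ tend to zero in every $W^{l,2}(\bar g)$ as
$L\to\infty$. They are $O(k^{-\infty})$ as $\tau\to\infty$.
\end{itemize}
\end{prop}

The operator in (iv) is the $p$-Laplacian of $k^{-2}\bar g$, up to a factor.

\begin{proof}
\emph{One cycle.} We work on the flat cylinder with metric $dt^2+dx^2$. The
\emph{size} of a wave is $e^{R_j}$, and $r_j$ is the $\ell^2$-norm of the sizes of
the waves in $U^j$. Suppose every component of $U$ is a single plane wave. One of
$U^1,U^2$ is active, with frequency in $\IZ^2\subset\IZ^m$ of large length $k$. Put
$h=k^{-1/10}$ and $\delta=e^{-1/h}$.

We rescale by $k$ and rotate the plane $\IR^2$ so that the active frequency is
$\kappa_0=\kappa^0$. The frequencies available on the torus now form a lattice of
mesh $h^{10}$. We assume that the other components, which we call \emph{passive},
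have frequencies of length at least $1$ and relative size at most $2\delta$. The
passive one of $U^1,U^2$ has relative size at least $e^{-C/h}$, and its frequency
lies in $\IR^2$ within $O(h)$ of $\kappa^{-1}$. In the first cycle it is
perpendicular to $\kappa^0$ instead. The frequencies of $U^3,\dots,U^m$ are
$e_j+O(h^2)$; these components are absent if $n=3$.

Since $\partial_\varrho d_i\ne0$, we can successively choose lattice vectors
$\xi_1,\kappa_1,\xi_2,\kappa_2\in\IR^2$ within $O(h)$ of
$\xi^1,\kappa^1,\xi^2,\kappa^2$ such that, up to $O(h^3)$,
\begin{align*}
d_1(\kappa_0)&=h,& d_1(\kappa_1)&=2h,& |\kappa_1|^2&=1+\tfrac14\gamma_1h^2,\\
d_2(\kappa_1)&=5h,& d_2(\kappa_2)&=-h,& |\kappa_2|^2&=|\kappa_1|^2-40\gamma_2h^2 .
\end{align*}
For $j\geq3$ let $\ell_j=\cos\vartheta\,e_j+\sin\vartheta\,\xi^1/|\xi^1|$. We fix
$\vartheta>0$ so small that $\ell_j$ satisfies (a) and
$0\le H_i(\ell_j)<H_i(\kappa^1)$. Note that $H_1(\ell_j)>0=H_i(e_j)$.

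To \emph{convert} a passive component, we add to it a second wave of relative size
$\delta$, wait until the first wave has size $\delta$ relative to the second, and
then drop the first. This takes time $O(h^{-2})$ if $\dot R$ for the new wave
exceeds $\dot R$ for the old one by at least $ch$. In each of the following steps
$U$ is given by \cref{formal}.
\begin{enumerate}
\item Introduce the pattern $\xi_1$ with $J_1=\delta$. By \eqref{amp}, $J_1$ enters
$[h/2,3h]$ in time $O(h^{-2})$. It stays there throughout steps (2) and (3).
\item Convert $U^3,\dots,U^m$, one at a time, to frequencies $\ell_j+O(h)$ of
squared length $1+c'h+O(h^2)$, with $c'>0$ small and fixed. Then convert the
remaining passive component to $\kappa_1$. The required rates follow from
\eqref{rate} and \cref{choice}(iv),(v).
\item Regard both $\kappa_0$ and $\kappa_1$ as active. By \eqref{exchange},
\[
p\beta(\dot R_{\kappa_1}-\dot R_{\kappa_0})
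=\gamma_1h(J_1-h/4)+O(h^3)\geq\gamma_1h^2/5 .
\]
Wait until $\kappa_0$ has relative size $\delta$, and regard it as passive.
\item Introduce $\xi_2$ with $J_2=\delta$. By \eqref{amp}, the bounds $J_1\leq3h$
and $J_2\leq6h$ persist, and
\[
\tfrac d{dt}\log(J_2/J_1)=3h-(b_2-1)J_1+(b_1-1)J_2+O(h^2)\geq h .
\]
After time $O(h^{-2})$ we have $J_1\leq\delta$ and $J_2\geq4h$. Drop $\xi_1$.
\item Convert $\kappa_0$ to $\kappa_2$, using
$H_2(\kappa^0)<H_2(\kappa^1)=H_2(\kappa^2)$.
\item Regard both $\kappa_1$ and $\kappa_2$ as active. The bound $J_2\leq6h$
persists, so
\[
p\beta(\dot R_{\kappa_2}-\dot R_{\kappa_1})
=\gamma_2h(40h-6J_2)+O(h^3)\geq3\gamma_2h^2 .
\]
Once $\kappa_2$ dominates, $J_2$ decays at a rate of at least $h/2$. Wait until
$J_2$ and the relative size of $\kappa_1$ are at most $\delta$. Drop $\xi_2$ and
regard $\kappa_1$ as passive.
\item Convert $U^3,\dots,U^m$ back to frequencies $e_j+O(h^2)$ of length at least
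$|\kappa_2|$. This is possible because their present squared length exceeds
$|\kappa_2|^2$ by about $c'h$.
\end{enumerate}

By \eqref{rate}, the components $U^3,\dots,U^m$ never gain relative size, apart from
$O(h^\infty)$. While passive, $U^1$ or $U^2$ has a relative growth rate between
$-Ch$ and $Ch^2$, and this lasts for a time $O(h^{-2})$. Thus passive components
always have relative size $O(\delta)$. The incoming waves in (3) and (6) start at
relative size at least $e^{-C/h}$, so these steps take time $O(h^{-3})$.

Between two steps we only add, remove or reclassify terms of relative size
$O(\delta^{1/2})$. By the uniqueness in \cref{formal}, the two expressions for each
component then agree up to a relative error $O(h^\infty)$, and we interpolate on a
unit interval. So the equation holds throughout with relative error $O(h^\infty)$.

By \cref{choice}(i) and $|\kappa_1|>|\kappa_2|$, the final state again satisfies our
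assumptions, with constants independent of the initial state. The active frequency
has grown, since $|\kappa_2|^2\geq1+9\gamma_2h^2$.

\emph{Iteration.} We repeat the cycle indefinitely, starting from $k=L$. Let $k(t)$
interpolate the lengths of the active frequencies smoothly, and put $d\tau=k\,dt$,
$\Gamma=k^2dx^2$. A cycle has $\tau$-length between $ch^{-2}$ and $Ch^{-3}$. Doubling
$k$ thus takes $\tau$-length $O(h^{-5})=O(k^{1/2})$, and $\int k^{-1}d\tau<\infty$.
Properties (iii) and (iv) on this part follow because $h\to0$. The condition on
$\kappa'$ in \cref{model} holds by the order of the vectors in \cref{choice}(i), and
it is evident for the remaining conversions.

\emph{The initial segment.} It remains to get from the frequencies $e_j$ to $Le_j$.
Put $\eta=L^{-n-1}$. We use waves $A(\tau)e^{-\beta\tau+i\kappa\cdot x}$ whose
frequencies have unit length for $\Gamma(\tau)$. If $\log A$ and $\Gamma$ vary at
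speed $O(\eta)$, the relative error is $O(\eta)$.

In this way we can change the sizes of the components at will. We can also move
$\Gamma$ among the metrics for which the current frequencies are unit vectors; their
Gram matrices form a convex set. Finally, after reducing one component to relative
size $\eta$, we can convert it to any other frequency of unit length, with $\eta$ in
the role of $\delta$.

For $i\neq j$, convert $\kappa_j$ to $2\kappa_j+2\kappa_i$, using a metric with
$\langle\kappa_i,\kappa_j\rangle=-7/8$. Then subtract $\kappa_i$ twice, each time
using a metric in which the two frequencies have inner product $1/2$. This doubles
$\kappa_j$. We do so for all $j$, and repeat $\log_2L$ times with the same list of
Gram matrices. We end with $\Gamma=L^2dx^2$ and reduce $U^2,\dots,U^m$ to relative
size $\delta$. On this segment we set $k=(\det\Gamma)^{1/2m}$.

The segment has length $O(L/\eta)$, and its cross sections have volume $O(L^m)$. So
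the squared Sobolev norms of the error are $O(\eta L^n)=O(1/L)$. The other
assertions are clear from the construction.
\end{proof}

\subsection{The central piece}

From now on $p=n$, except in \cref{model_lem}. We shall attach two cascades to a map
of large energy on $\mathcal C=\IR\times T^m$. For $b$ in the open unit ball of
$\IR^{2m+1}$, let $\mathfrak m_b$ be the standard M\"obius transformation of
$S^{2m}$ with conformal factor
\[
\Theta_b(y)=\frac{1-|b|^2}{|y-b|^2}.
\]
Put $F_*=m^{-1/2}(e^{ix_1},\dots,e^{ix_m})$ and $\theta=\frac{2n+2}{2n+3}$.

\begin{prop}\label{body}
For every $\epsilon>0$ there are a metric $g_*=d\tau^2+\Gamma(\tau)$ on $\mathcal C$
and an $n$-harmonic embedding
$\Phi_*=(\sin\varphi(\tau)F_*,\cos\varphi(\tau))$ into $S^{2m}$, with energy
$E_*=\int|d\Phi_*|^n>1/\epsilon$, such that the following holds.
\begin{itemize}
\item[(i)] For some $\tau_0$, we have $\Gamma=dx^2$ and $\varphi'=\beta\sin\varphi$
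on $\{|\tau|\geq\tau_0\}$.
\item[(ii)] If $0\neq u\in L^2(|d\Phi_*|^n)\cap W^{1,2}_{loc}$ is orthogonal to $1$
and to the components of $\Phi_*$, then
$\int|d\Phi_*|^{n-2}|du|^2>\int|d\Phi_*|^nu^2$.
\item[(iii)] For all $b$,
\begin{align*}
\int(b\cdot\Phi_*)^2|d\Phi_*|^n&\leq(1+\epsilon)\,\frac{\theta|b|^2}{n+1}\,E_*,\\
\int\Theta_b(\Phi_*)^n|d\Phi_*|^n&\leq(1+\epsilon)
\Big[\theta+(1-\theta)\Big(\frac{1-|b|^2}{1+|b|^2}\Big)^n\Big]E_* .
\end{align*}
\end{itemize}
\end{prop}

\begin{proof}
We let the dual metric of $\Gamma$ be $|\xi|^2+2\alpha\xi_1\xi_2$. Here
$\alpha\in(-1,1)$ is a smooth function of $\varsigma=\log\sin\varphi$ which vanishes
for $\varsigma\leq-D$. Write $\varphi'=\mu\sin\varphi$, with $\varphi(0)=\pi/2$. Then
\eqref{nharm} reduces to
\[
\frac{d\log Z}{d\varsigma}=\mu^{-2}-m,\qquad
Z=(1-\alpha^2)^{-1/2}\mu(1+\mu^2)^s .
\]
We take the solution with $\mu=\beta$ for $\varsigma\leq-D$. It exists up to
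$\varsigma=0$ and defines a smooth map, for which
\begin{equation}\label{density}
|d\Phi_*|^ndV=Z(1+\mu^{-2})\sin^m\varphi\,d\varphi\,dx .
\end{equation}

On $(-D,0]$ the functions $\mu_0=(m+\frac12)^{-1/2}$ and
$Z_0=Z(-D)e^{(\varsigma+D)/2}$ solve the equation for a positive function
$\alpha_0$. We choose $\alpha$ far out in a rapidly oscillating sequence with
$|\alpha|\leq\alpha_0$, $|\alpha|\to\alpha_0$ almost everywhere, and $\alpha\to0$
weakly on $(-D,0)$. We also require that $\alpha\neq0$ on some interval $(-D,-D')$.
Along the sequence $Z\to Z_0$ uniformly, $\mu\to\mu_0$ boundedly almost everywhere,
and $\mu\geq\mu_0-o(1)$.

For (ii) we expand $u$ in Fourier modes $\xi\in\IZ^m$. For $\xi=0$ we have a
Sturm--Liouville problem with discrete spectrum. Its eigenfunctions $1$ and
$\cos\varphi$ have no and one zero, so they are the first two. For $\xi\neq0$ we
write the mode as $v\sin\varphi$. Compactly supported functions are dense, by
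truncation and cut-off, so the difference of the two sides in (ii) is a multiple of
\[
\int Z\sin^{m+2}\varphi\,\Big(|v_\varphi|^2
+\frac{|\xi|^2+2\alpha\xi_1\xi_2-1}{\mu^2\sin^2\varphi}\,|v|^2\Big)d\varphi .
\]
If $\xi_1\xi_2=0$, this is positive unless $|\xi|=1$ and $v$ is constant. Otherwise
the numerator is at least $1\pm2\alpha$. Since $\alpha/\mu^2\to0$ weakly, both
resulting forms are positive definite far out in the sequence.

For (iii) we compare moments with those of the round $S^n$. Let $e\in\IC^m$ be a
unit vector and $X=e\cdot F_*$. Then $\Delta X=-X$ and $|dX|^2\leq(1-X^2)/m$. So the
means $M_j$ of $X^{2j}$ satisfy $M_j\leq\frac{2j-1}{m+2j-1}M_{j-1}$. A coordinate
function on $S^m$ satisfies this recursion with equality. As $M_1=1/2m$, the ratio
of $M_j$ to the corresponding moment on $S^m$ is at most
$\frac{m+1}{2m}\leq\frac34$ for all $j\geq1$.

The mean of $\sin^{2j}\varphi\cos^{2l}\varphi$ for the density
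$\sin^{m+1/2}\varphi$, divided by that for $\sin^m\varphi$, equals
\[
\prod_{i<j}\Big(1+\frac1{2(n+2i)}\Big)\Big/
\prod_{i<j+l}\Big(1+\frac1{2(n+1+2i)}\Big).
\]
This is at most $\theta$ if $j=0<l$, and it is always at most $7/6$. Note that
$\frac34\cdot\frac76<\theta$. By the binomial theorem, every even moment of positive
order of a linear function for the normalized measure
$\sin^{m+1/2}\varphi\,d\varphi\,dx$ is therefore at most $\theta$ times that of a
linear function of the same norm on $S^n$. For $\sin^m\varphi\,d\varphi\,dx$ the
same holds with $1$ in place of $\theta$. Odd moments vanish.

Now $\Theta_b=(1-|b'|^2)^{1/2}/(1-b'\cdot y)$ with $b'=2b/(1+|b|^2)$, and
$\Theta_b^n$ has mean $1$ on $S^n$. Expanding in powers of $b'\cdot y$ gives (iii),
with $\epsilon=0$, for the first of these measures. The density \eqref{density} is at
most $(1+o(1))ce^{D/2}\sin^{m+1/2}\varphi+C\sin^m\varphi$, and its mass is that of
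the first term up to $O(1)+o(e^{D/2})$. Here $c$ and $C$ depend only on $n$. It now
suffices to take $D$ large.
\end{proof}

\subsection{Correction of the metric}

We shall remove the error by perturbing both the map and the metric. The
obstructions are Jacobi fields $\psi$ along which the stress tensor
$|d\Phi|^{p-2}(G-\frac1p|d\Phi|^2g)$ is stationary, where $G$ is the pull-back
metric. If $\dot G$ is the variation of $G$ along $\psi$ and
$\mathfrak t=\tr\dot G$, this condition reads
\begin{equation}\label{stress}
\dot G=\mathfrak t\Big(\frac12g-s\frac{G}{\tr G}\Big).
\end{equation}
For a model, the limiting equations are obtained by replacing $(U^j,\psi^j)$ with
$(c_j^{1/2}U^j,c_j^{-1/2}\psi^j)$, and they make sense also when $c_j=0$. Namely,
$G=\sum c_j\re(d\bar U^j\otimes dU^j)$, the tensor $\dot G$ is twice the
symmetrization of $\sum\re(d\bar U^j\otimes d\psi^j)$, and
\begin{equation}\label{jacobi}
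\dv\big(a\nabla\psi^j+a\,c_j\rho\,\nabla U^j\big)=0,\qquad
a=e^{-2s\beta\tau},\quad \rho=s\,\mathfrak t/\tr G .
\end{equation}

\begin{lem}\label{model_lem}
Let $p>2$. If $\psi$ satisfies \eqref{stress} and \eqref{jacobi} on a model and
$e^{-(p-1)\beta\tau}\psi$ is tempered, then $\psi=0$.
\end{lem}

\begin{proof}
Using the real inner product, put $f=F\cdot\psi$, $f_i=\partial_iF\cdot\psi$ and
$f_{ij}=\partial_i\partial_jF\cdot\psi$. Then
\begin{gather*}
e^{\beta\tau}\dot G_{\tau\tau}=-2\beta\partial_\tau f,\qquad
e^{\beta\tau}\dot G_{\tau i}=(\partial_\tau+\beta)f_i-\beta\partial_if,\\
e^{\beta\tau}\dot G_{ij}=\partial_if_j+\partial_jf_i-2f_{ij}.
\end{gather*}

We first show that $\mathfrak t=0$. For $p\neq n$ this follows from the trace of
\eqref{stress}. Let $p=n$. Since $G_{\tau i}=0$ and $G_{\tau\tau}=\tr G/n$, we have
$\dot G_{\tau i}=0$, $\dot G_{\tau\tau}=\mathfrak t/n$ and
$\sum\dot G_{ii}=m\dot G_{\tau\tau}$. Using $\sum f_{ii}=-f$ and $m\beta^2=1$, we
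eliminate the $f_i$ and find
\[
\Delta_xf+(1+\beta^{-1}\partial_\tau)^2f=0 .
\]
Let $(\omega,\xi)$ be dual to $(\tau,x)$. The Fourier transform of
$e^{-m\beta\tau}f$ is then supported in $\{\omega=0,\ |\xi|=n\}$. Hence so is that
of $e^{-n\beta\tau}\rho$.

If $c_j=0$, then by \eqref{jacobi} the transform of $e^{-m\beta\tau}\psi^j$ is
supported in $\{|\xi|=1\}$. Such a component contributes to $\rho$ only in
$\{|\xi|\leq2\}$. For the other components, $\psi^j/U^j$ is the response
\eqref{response} to $c_j\rho$, with $\lambda=n\beta+i\omega$. Near
$\{\omega=0,\ |\xi|=n\}$ the transform of $e^{-n\beta\tau}\rho$ is therefore
annihilated by $1-\sum c_j\chi(\kappa_j)$. On this set $z=0$, $\varrho<1$ and
$|\xi|^2>2K$, so $\chi\leq0$ by \eqref{chi}. Thus $\rho=0$.

It follows that $\dot G=0$. The operators $\partial_\tau$ and $\partial_\tau+\beta$
are injective on our class of functions, so $f=f_i=f_{ij}=0$. It remains to see that
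the first two derivatives of $F$ span $\IC^m$ over $\IR$ on a dense set.

Let $j$ be the exceptional index, or any index if there is none. Let $\partial$ be
the derivative in the direction dual to $\kappa_j$, and let $b$ be the $j$-th
coordinate of $\kappa'$. Then $\partial$ annihilates the other components, and
\[
\im\big(\overline{\partial F^j}\,\partial^2F^j\big)=|A|^2+b^3|A'|^2
+b(1+b)\re\big(\bar AA'e^{i(\kappa'-\kappa_j)\cdot x}\big)\not\equiv0 .
\]
So $\partial F$ and $\partial^2F$ span the $j$-th copy of $\IC$ on a dense set.
Modulo this copy, the derivatives in the other dual directions span the remaining
copies.
\end{proof}

\begin{lem}\label{body_lem}
A Jacobi field $\psi$ along $\Phi_*$ which satisfies \eqref{stress} is of the form
$N\Phi_*$ with $N\in\mathfrak{so}(2m+1)$.
\end{lem}

\begin{proof}
Let $\psi$ vary $\varphi$ by $\dot\varphi$ and $F_*^j$ by $(u_j+iv_j)F_*^j$, where
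$\sum u_j=0$. Then
\begin{gather*}
\dot G_{\tau\tau}=2\varphi'\partial_\tau\dot\varphi,\qquad
\dot G_{\tau j}=\varphi'\partial_j\dot\varphi+\tfrac1m\sin^2\varphi\,\partial_\tau v_j,\\
\dot G_{ij}=\tfrac1m\sin^2\varphi\,
\big(\partial_iv_j+\partial_jv_i+2(u_j+\dot\varphi\cot\varphi)\delta_{ij}\big).
\end{gather*}
By \eqref{stress}, $\dot G_{\tau j}=0$ and
$\dot G_{12}=\frac12\mathfrak t\,\Gamma_{12}$. On the end $\{\tau\geq\tau_0\}$, by
which we mean the whole component of $\{\varsigma\le-D\}$, we have
$\dot G=\mathfrak t g_*/n$.

Consider the Fourier mode $\xi$ of these functions. The $\tau$-derivative of
$\partial_1v_2+\partial_2v_1$ is a non-zero multiple of $\xi_1\xi_2\dot\varphi$, and
$\partial_1v_2+\partial_2v_1$ vanishes on the end. If $\xi_1\xi_2\neq0$, then
$\dot\varphi=0$ and hence $\mathfrak t=0$ on the end. If $\xi_1\xi_2=0$, then
$\dot G_{12}$ vanishes everywhere, so $\mathfrak t=0$ wherever $\alpha\neq0$. In
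particular $\mathfrak t$ vanishes to infinite order at $\tau_0$. On the end, up to
and including $\tau_0$, the mode solves an ordinary differential equation with
analytic coefficients. So again $\mathfrak t=0$ there.

Thus $\dot G=0$ on the end. It follows that $\dot\varphi$ is independent of $\tau$
and that $\sum\partial_jv_j=-m\dot\varphi\cot\varphi$. Differentiating in $\tau$
gives $\Delta_x\dot\varphi=-\dot\varphi$. After subtracting an infinitesimal
rotation we may therefore assume that $\dot\varphi=0$.

Then $u_j$ and $v_j$ are independent of $\tau$, and
$\psi=(\sin\varphi\,\Psi(x),0)$. Since $\mathfrak t=0$, the Jacobi equation gives
$\Delta_x\Psi=-\Psi$. So $\Psi=NF_*$ for a real matrix $N$. As $F_*\cdot NF_*=0$,
the symmetric part of $N$ is a real scalar on each copy of $\IC$. These scalars
vanish because $\dot G_{jj}=0$. Hence $\psi$ is an infinitesimal rotation on the
end, and then everywhere, by uniqueness for each Fourier mode.
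\end{proof}

Fix $\Phi_*$. On its ends, $\sin\varphi=ce^{-\beta|\tau|}(1+O(e^{-2\beta|\tau|}))$.
Near $|\tau|=L$ we use a cut-off function to pass from $\Phi_*$ to
$(U,\mp\sqrt{1-|U|^2})$, where $U$ is a translate of the map in \cref{cascade_prop},
multiplied by a constant. This defines a metric $\bar g$ and a map $\Phi_L$ on
$\mathcal C$. We extend $k$ by $1$ and $r_j$ by $m^{-1/2}\sin\varphi$, with the same
cut-off. A vector field $V=(V^1,\dots,V^m,V^0)$ along $\Phi_L$, and its derivatives,
will be measured by the components $V^j/r_j$ and $V^0$.

\begin{prop}\label{correct}
For large $L$ there are a smooth tangent field $V$ and a smooth symmetric tensor $S$
such that $\Phi=(\Phi_L+V)/|\Phi_L+V|$ is $n$-harmonic for $\bar g+S$. Both tend to
zero in $C^2(\mathcal C,\bar g)$ as $L\to\infty$, and both are $O(k^{-\infty})$ as
$|\tau|\to\infty$.
\end{prop}

\begin{proof}
Let $\mathcal F(V,S)$ be the left-hand side of \eqref{nharm} for $\Phi$ and
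$\bar g+S$, multiplied by $|d\Phi_L|^{2-n}dV_{\bar g+S}/dV_{\bar g}$ and projected to
the tangent space at $\Phi_L$. The metrics $\bar g$ have uniformly bounded geometry,
and $|d\Phi_L|^2$ is comparable to $\sum r_j^2$. In our normalized components,
$\mathcal F$ is therefore a smooth function of the $2$-jet of $V$ and the $1$-jet of
$S$, with bounds independent of $L$ and of the point. The curvature of the target
adds only $O(|U|^2)=O(e^{-\beta|\tau|})$ to the error in \cref{cascade_prop}, and
only for $|\tau|\geq L-1$. So $\mathcal F(0,0)\to0$ in every $W^{l,2}$, and
$\mathcal F(0,0)=O(k^{-\infty})$ at infinity.

Write the linearization as $\mathcal LV+\mathcal MS$. The principal symbol of
$\mathcal L$ is a bounded rank one perturbation of $|\xi|^2$ times the identity, with
determinant at least $|\xi|^{4m}$. So $\mathcal L$ is uniformly elliptic. Fix a
compactly supported function $0\ne\zeta\geq0$ and a basis $N_i$ of
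$\mathfrak{so}(2m+1)$. Put
\[
\mathcal K\psi=\sum_i\langle\psi,\zeta N_i\Phi_*\rangle_{L^2}\,\zeta N_i\Phi_*,
\qquad
\mathcal P=\mathcal L\mathcal L^*+\mathcal M\mathcal M^*+\mathcal K .
\]

We claim that $\mathcal P\geq c>0$ on $L^2$, uniformly for large $L$. Otherwise there
are unit vectors $\psi_L$ with
$\langle\mathcal P\psi_L,\psi_L\rangle\leq\eps_L^2\to0$. Fix a point
$o\in\mathcal C$. The measure
\[
\mathfrak n=\big(|\psi_L|^2+\eps_L^{-2}|\mathcal L^*\psi_L|^2
+\eps_L^{-2}|\mathcal M^*\psi_L|^2\big)dV
+\eps_L^{-2}\langle\mathcal K\psi_L,\psi_L\rangle\,\delta_o
\]
has mass at most $2$. Let $D_L\to\infty$ so slowly that balls of radius $r\leq D_L$
have volume at most $Cr^n$. Integrating both sides over $y$, we see that some point
$y=y_L$ satisfies
\[
\int_{B(y,D_L)}(1+d(y,\cdot))^{-n-1}\,d\mathfrak n\leq C\int_{B(y,1)}|\psi_L|^2\neq0 .
\]
We normalize the last integral to be $1$. By elliptic estimates a subsequence
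converges, around $y_L$, to a non-zero tempered solution of
$\mathcal L^*\psi=\mathcal M^*\psi=0$.

Second derivatives of the energy are symmetric. After undoing the normalizations,
$\psi$ is thus a Jacobi field satisfying \eqref{stress}. If $y_L$ is unbounded, the
limit is a model and the normalizing factor is $e^{m\beta\tau}$, which contradicts
\cref{model_lem}. If $y_L$ is bounded, \cref{body_lem} gives the field $N\Phi_*$.
The atom of $\mathfrak n$ at $o$ shows that
$\int\zeta|d\Phi_*|^{n-2}|N\Phi_*|^2=0$, a contradiction. This proves the claim.

By elliptic estimates, $\mathcal P\colon W^{l+4,2}\to W^{l,2}$ has a uniformly
bounded inverse. For fixed $l>n$ the contraction principle now gives a solution of
\[
\mathcal F(\mathcal L^*\psi,\mathcal M^*\psi)+\mathcal K\psi=0,\qquad
\|\psi\|_{W^{l+4,2}}\leq C\|\mathcal F(0,0)\|_{W^{l,2}}\to0 .
\]
We put $V=\mathcal L^*\psi$ and $S=\mathcal M^*\psi$.

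The same estimate holds with $\psi$ and $\mathcal F(0,0)$ multiplied by any bounded
positive weight whose logarithm has small derivatives and which equals $1$ near
$\operatorname{supp}\zeta$. Indeed, conjugation changes $\mathcal P$ only slightly,
and the nonlinear terms are absorbed. By \cref{cascade_prop}(iii), such weights can
increase to a multiple of any given power of $k$. Interior regularity for the
elliptic equation satisfied by $\psi$ then gives $\psi=O(k^{-\infty})$.

Finally, $\mathcal K\psi=\zeta N\Phi_*$ for some $N$. Pair the left-hand side of
\eqref{nharm} with $N\Phi$ and integrate. The integrand is the divergence of
$|d\Phi|^{n-2}\nabla\Phi\cdot N\Phi$, which decays exponentially, so the integral is
zero. On the other hand it equals
$-\int\zeta|d\Phi_*|^{n-2}|N\Phi_*|^2+o(1)|N|^2$. Hence $N=0$ for large $L$.
\end{proof}

\subsection{Maximality}

We use two standard tools. The first is Hersch's lemma \cite{Her}, in the form given
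in \cite{Lau}: if a probability measure on a sphere has no atom of mass at least
$1/2$, then some $\mathfrak m_b$ has mean zero for it.

The second is \cite[Theorem 1.1]{GNY}. Let $Y$ be a compact metric space in which
every ball is covered by $N$ balls of half the radius, with a finite non-atomic Borel
measure. Then there are two annuli $\{r\leq d(y,\cdot)<r'\}$, each containing a
fraction $c(N)>0$ of the mass, whose doubles $\{r/2\leq d(y,\cdot)<2r'\}$ are
disjoint.

\begin{proof}[Proof of \cref{main}]
Embed $T^m$ in a ball inside $\Omega$. Change $g_0$ inside $\Omega$ so that it equals
$dt^2+dx^2$ on a collar of this torus. The torus cuts $M$ into two pieces $M_\pm$.
Between them we insert $\mathcal C$ with the metric $k^{-2}(\bar g+S)$.

In the coordinate $t$ with $dt=d\tau/k$, the cylinder has finite length. At its ends
the metric is $dt^2+dx^2+O(k^{-\infty})$, and each derivative in $(t,x)$ costs only a
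factor $k$. So we obtain a smooth metric $g$ on $M$. As $r_j=O(k^{-\infty})$, the map
$\Phi$ extends smoothly by the two poles on $M_\pm$. It is $n$-harmonic by conformal
invariance, and (i) holds.

Put $E=\int|d\Phi|^n$. As $L\to\infty$, we have $\Phi\to\Phi_*$ locally in $C^1$ and
$E\to E_*$. We shall first take $\epsilon$ in \cref{body} small, and then $L$ large.
The constants $c,C$ below depend on neither.

\emph{Step 1: $\lambda_1(|d\Phi|^2)=1$.} By \eqref{nharm}, the components of $\Phi$
have mean zero for $|d\Phi|^n$ and lie in the kernel of the form
$\int|d\Phi|^{n-2}|du|^2-\int|d\Phi|^nu^2$. If the assertion fails for a sequence
$L\to\infty$, there are functions $u_L$, orthogonal to $1$ and to these components,
with
\[
\int|d\Phi|^{n-2}|du_L|^2<\int|d\Phi|^nu_L^2=1 .
\]

Suppose $u$ is supported where the last component satisfies $\Phi^0>1-r^2$, with $r$
small. Then $v=\Phi^0-1+2r^2$ is positive there and
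$-\dv(|d\Phi|^{n-2}\nabla v)=|d\Phi|^n\Phi^0$. Testing with $u^2/v$ gives
\[
\int|d\Phi|^nu^2\leq Cr^2\int|d\Phi|^{n-2}|du|^2 .
\]
Among $N$ consecutive dyadic shells around the pole, one carries at most $1/N$ of the
mass of $|d\Phi|^nu_L^2$. We cut off $u_L$ in the preimage of that shell. The mass
closer to the pole is then at most $C(r^2+1/N)$, and similarly at the other pole. So
no mass escapes to the ends. A subsequence of $u_L$ converges to a function which
contradicts \cref{body}(ii).

\emph{Step 2: $\Lambda_1(M,[g])\geq E^{2/n}$.} Put $f_0=|d\Phi|^2$. For
$\eta\in(0,1)$ and $r>0$,
\[
(f_0+r)^s\geq(1-\eta)f_0^s+\eta r^s,\qquad
(f_0+r)^{n/2}\leq(1+\eta)f_0^{n/2}+C_\eta r^{s+1}.
\]
On the hyperplane $\int u\,dV_{f_0}=0$ we have Step 1, and also a Poincar\'e
inequality for $g$. By the min-max principle,
$\lambda_1(f_0+r)\geq(1-\eta)/(1+\eta)$ for small $r$. This proves the claim.

Now let $f\geq0$ satisfy $V_f(M)=1$. It remains to show that
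$\lambda_1(f)\leq E^{2/n}$, with equality only for $f=E^{-2/n}f_0$. By H\"older's
inequality,
\begin{equation}\label{holder}
\int f^s|du|^2dV_g\leq\|du\|_{L^n}^2 ,
\end{equation}
and the right-hand side is conformally invariant. Let $X_\pm$ be the union of
$M_\pm$ and $\{\pm\tau\geq\tau_0+1\}$, and let $X=X_+\cup X_-$.

\emph{Step 3: the case $V_f(X)\geq1/4$.} Say $V_f(X_+)\geq1/8$. Up to a conformal
factor, $Y=M_+\cup\{\tau\geq\tau_0\}$ is uniformly bi-Lipschitz to $M_+$ with a
product cylinder attached, by \cref{cascade_prop}(ii). Whatever the length of this
cylinder, the latter space has a uniform covering number, and its balls have volume
at most $Cr^n$.

We apply \cite{GNY} to the restriction of $V_f$ to $X_+$. The piecewise linear
functions of the distance which equal $1$ on the annuli and vanish outside their
doubles satisfy $\|du\|_{L^n}\leq C$. This remains true after a fixed cut-off in
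$\{\tau_0\leq\tau\leq\tau_0+1\}$. We obtain two disjointly supported functions with
$\int u^2dV_f\geq c$. By \eqref{holder}, $\lambda_1(f)\leq C$. This is less than
$\frac12E^{2/n}$ for small $\epsilon$.

\emph{Step 4: the case $V_f(X)<1/4$.} The map $\Phi$ embeds $M\setminus X$, so
$\Phi_*V_f$, the image of $V_f$ under $\Phi$, has no atom of mass at least $1/4$.
Choose $b$ with $\int\mathfrak m_b\circ\Phi\,dV_f=0$. Using the components of
$\mathfrak m_b\circ\Phi$ as test functions, we get
\begin{equation}\label{test}
\lambda_1(f)\leq\int f^s\,\Theta_b(\Phi)^2|d\Phi|^2\leq E(b)^{2/n},\qquad
E(b)=\int\Theta_b(\Phi)^n|d\Phi|^n .
\end{equation}
We have
\[
\Theta_b^n=1+2n\,b\cdot y+2n\big((n+1)(b\cdot y)^2-|b|^2\big)+O(|b|^3),
\]
and $\int\Phi|d\Phi|^n=0$. By the first inequality in \cref{body}(iii), there is
$b_0=b_0(n)>0$ such that $E(b)\leq(1-c|b|^2)E$ for $|b|\leq b_0$.

Suppose $|b|\geq b_0$, and put $r=\sin\varphi(\tau_0+1)$. Choose $\tau_1$ with
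$\sin\varphi(\tau_1)=r/4$, and let $X'=M\setminus\{|\tau|<\tau_1\}$. Then $\Phi(X')$
has distance at least $cr$ from $\Phi(M\setminus X)$, and
$\int_{X'}|d\Phi|^n\leq Cr^n$. Recall that
$|\mathfrak m_by-\mathfrak m_by'|^2=\Theta_b(y)\Theta_b(y')|y-y'|^2$. For
$y\in\Phi(X')$ and $y',y''\in\Phi(M\setminus X)$ this gives
\[
|\mathfrak m_by'-\mathfrak m_by''|
\leq\frac{4|y'-y''|}{\Theta_b(y)\,|y-y'|\,|y-y''|}\leq\frac{C}{r\,\Theta_b(y)} .
\]
The set $\mathfrak m_b\Phi(M\setminus X)$ carries at least $3/4$ of a measure with
mean zero, so its diameter is at least $2/3$. Hence $\Theta_b\leq C/r$ on
$\Phi(X')$, and $X'$ contributes at most $C$ to $E(b)$.

On the compact set $\{|\tau|\leq\tau_1\}$, let $x_0$ minimize $|\Phi-b|$. Let $O$ be
a rotation with $O\Phi(x_0)=\Phi_*(x_0)$ which tends to the identity as
$L\to\infty$. Since $\Phi$ converges in $C^1$ to an embedding,
\[
|O\Phi(x)-\Phi_*(x)|\leq o(1)|\Phi(x)-\Phi(x_0)|\leq o(1)|\Phi(x)-b|
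\]
on this set, uniformly in $b$. Thus
$\Theta_b(\Phi)\leq(1+o(1))\Theta_{Ob}(\Phi_*)$ there. The second inequality in
\cref{body}(iii) now yields $E(b)\leq(1-c)E_*+C$.

Altogether we have shown that
\begin{equation}\label{strict}
E(b)\leq(1-c|b|^2)E
\end{equation}
for the point $b$ chosen above. By \eqref{test}, $\lambda_1(f)\leq E^{2/n}$. Equality
forces $b=0$ and equality in H\"older's inequality, that is, $f=E^{-2/n}f_0$.
Together with Steps 1 and 2 this proves (ii) and (iii). Finally,
$\Lambda_1(M,[g])=E^{2/n}\to\infty$ as $\epsilon\to0$.
\end{proof}

\section{Applications}\label{appl}

The first application concerns the variational problem, the second the equation.

\subsection{Conformal spectrum}

By \cite[Theorem 1.2]{Mat}, metrics $fg$ of unit volume with scalar curvature bounded
in $L^p$, $p>n/2$, and with $\lambda_1\geq B>\Lambda_1(S^n,[g_{st.}])$ satisfy a
uniform bound $f\geq c>0$. In our conformal classes no maximizing sequence is of this
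kind.

\begin{thm}\label{conf_spec}
The metric in \cref{main} can be chosen with the following further properties.
\begin{itemize}
\item[(i)] Let $f_lg$ be smooth metrics of unit volume with
$\lambda_1(f_l)\to\Lambda_1(M,[g])$. Then $f_l$ converges in $L^{n/2}$ to a multiple
of $|d\Phi|^2$, and $\int|\mathrm{Scal}_{f_lg}|^p\,dV_{f_l}\to\infty$ for every
$p>n/2$.
\item[(ii)] If a smooth metric $g'$ agrees with $g$ on $\{d\Phi\neq0\}$ and
$\frac12g\leq g'\leq2g$, then $\Lambda_1(M,[g'])=\Lambda_1(M,[g])$.
\end{itemize}
\end{thm}

\begin{proof}
For large $l$ we are in Step 4. By \eqref{test} and \eqref{strict}, $b_l\to0$ and
$\int f_l^s|d\Phi|^2\to\|d\Phi\|_{L^n}^2$. The functions $f_l^s$ are unit vectors in
the uniformly convex space $L^{n/(n-2)}$, so they converge to a multiple of
$|d\Phi|^{n-2}$. We may assume that $\Lambda_1(M,[g])>\Lambda_1(S^n,[g_{st.}])$. A
subsequence with bounded curvature integrals would then satisfy $f_l\geq c>0$, which
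is impossible because the limit vanishes on $M_\pm$.

For (ii), observe that the metric on $M_\pm$ affects the choice of $\epsilon$ and $L$
only through the bi-Lipschitz constant in Step 3.
\end{proof}

\subsection{Unique continuation}

Leaving out the central piece, we can treat all exponents $p>2$, with a target of
fixed dimension.

\begin{thm}\label{ucp}
Let $p>2$ and $n\geq3$. There are a smooth metric on $\IR\times T^{n-1}$, equal to
$dt^2+dx^2$ for $t\geq0$, and a smooth map $U\colon\IR\times T^{n-1}\to\IR^4$ with
\[
\dv(|dU|^{p-2}\nabla U)=0 ,
\]
such that $U=0$ for $t\geq0$ and $dU\neq0$ everywhere on $\{t<0\}$.
\end{thm}

\begin{proof}
By taking products with a flat torus we reduce to $n=3$. Extend the data of
\cref{cascade_prop} to $\tau\leq0$ by the exact solution in part (i) of that
proposition. We repeat the proof of \cref{correct} for the $p$-Laplace system of
$k^{-2}(\bar g+S)$, with the Euclidean target $\IC^2$ and with $\mathcal K=0$. Now
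every limit is a model, so only \cref{model_lem} is needed. We obtain an exact
solution with $dU\neq0$. As in the proof of \cref{main}, the end $\tau\to+\infty$
lies at finite distance, where the metric extends smoothly by the flat one and $U$
extends smoothly by zero.
\end{proof}

\end{document}
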